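\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calS}{\mathcal S}
\newcommand{\calV}{\mathcal V}
\newcommand{\calX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[The optimal Manin--Mumford bound in genus two]{The optimal Manin--Mumford bound for all but\\ finitely many curves of genus two}
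\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a complex curve of genus two, embedded in its Jacobian by a Weierstrass point. We prove that, apart from finitely many isomorphism classes, $C$ contains at most $22$ torsion points. The bound is optimal, since Poonen constructed infinitely many curves with at least $22$. The relative Manin--Mumford theorem reduces the problem to counting points of a non-isotrivial curve in subgroups generated by a single point. We carry out this count using intersection theory, the Gauss--Manin connection, and expansions at degenerate fibers. We also prove that a non-isotrivial curve of genus two, embedded in the same way, contains at most $16$ torsion points.
\end{abstract}

\maketitle

\section{Introduction}

By Raynaud's theorem \cite{Ray}, a complex curve of genus at least two contains finitely many torsion points of its Jacobian. Mazur asked whether their number is bounded in terms of the genus. DeMarco, Krieger and Ye \cite{DKY} obtained such a bound for bielliptic curves of genus two, and K\"uhne \cite{Kuh} obtained it in general; see also \cite{GH}, and \cite{YYZ} for explicit estimates. The known upper bounds are far larger than the known examples.

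In this paper, we find the optimal bound in genus two, up to finitely many curves. Let $C$ be a curve of genus two with Jacobian $J$, and let $W$ be a Weierstrass point. The \emph{hyperelliptic torsion packet}
\[
T(C):=\{P\in C: P-W\text{ is torsion in }J\}
\]
does not depend on $W$, and it contains the six Weierstrass points. Poonen \cite{Poo} proved that $\#T(C)\ge22$ for infinitely many curves $C$. Stoll found a curve with $\#T(C)=34$; see \cite{FS}. It has remained open whether a value larger than $22$ occurs infinitely often. Our main result says that it does not.

\begin{theorem}\label{thm:main}
Up to isomorphism, only finitely many complex curves $C$ of genus two satisfy $\#T(C)>22$.
\end{theorem}

No assumption is made on the Jacobian or on the automorphism group. The exceptional set is nonempty, by Stoll's example, and our proof does not determine it. We do not treat torsion packets that contain no Weierstrass point.

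One step of the proof is a bound over function fields.

\begin{theorem}\label{thm:geom}
Let $K$ be the function field of a complex curve, and let $C/K$ be a non-isotrivial curve of genus two. Then $\#T(C_{\bar K})\le16$.
\end{theorem}

For comparison, Looper, Silberman and Wilms \cite{LSW} proved the bound $16g^2+32g+124$, which is valid in every genus $g\ge 2$, for every torsion packet and in every characteristic.

\subsection{The unlikely intersection input}
The passage from complex curves to function fields uses the relative Manin--Mumford theorem of Gao and Habegger, whose proof combines a height bound with the Pila--Zannier strategy. Recall that the \emph{Betti map} of a section of an abelian scheme is the locally defined map giving its real coordinates in a basis of periods.

\begin{theorem}[{\cite[Thms.~1.1 and~1.3]{GH}}]\label{thm:GH}
Let $\mathcal B\to Z$ be an abelian scheme of relative dimension $h\ge1$ over a smooth complex variety, and let $Q$ be a section whose multiples are Zariski dense in $\mathcal B$. If $Q$ takes torsion values on a Zariski dense subset of $Z$, then its Betti map has rank $2h$ at some point.
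\end{theorem}

\subsection{Proof outline}
If Theorem~\ref{thm:main} fails, Theorem~\ref{thm:GH} produces a family of curves with nine pairs of non-Weierstrass points. Either these points are torsion, or the family has dimension one and they all come from one point of an elliptic curve, or it has dimension two and they all come from one point of a simple abelian surface.

Theorem~\ref{thm:geom} excludes the first case. In the last case, the points satisfy an overdetermined system of differential equations, whose solutions we count on a ruled surface. When there is real multiplication, we degenerate to a product of elliptic curves instead.

The second case contains Poonen's examples, so the estimates must be exact. If no point ever specializes to a nonseparating node, a three-point inequality for heights gives a contradiction. If some point does, its position determines the size of the generating point, and we count all the points in that one degenerate fiber.

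Several tools are adapted from earlier work. The height inequality is a form of Mumford's gap principle \cite{Mum65}, with contributions from reduction graphs as in \cite{Zha,LSW}. The differential equations go back to Manin \cite{Man} and Buium \cite{Bui}. Relations among roots of unity at degenerate fibers were used for torsion divisors in genus two by McMullen \cite{McM}.

Section~2 treats degenerations and proves Theorem~\ref{thm:geom}. Sections~3 and~4 deal with simple and split Jacobians. Theorem~\ref{thm:main} is proved in Section~5 and applied to Pell equations in Section~6.

\subsection*{Notation and conventions}
\begin{enumerate}
\item The hyperelliptic involution is $\iota$. A \emph{pair} is a set $\{P,\iota P\}$ with $P\ne\iota P$. We write $[P]$ for the class of $P-W$ in $J\otimes\QQ$, and $\Hom^0$, $\End^0$ for $\Hom\otimes\QQ$, $\End\otimes\QQ$.
\item We pass to finite covers of the base without comment.
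\item Given a local parameter $t$, we write $\ord$ for the order in $t$ and $\bar g$ for the leading coefficient of $g$. The symbols $O$ and $o$ refer to this order. For a function on the total space, order and leading coefficient are taken along a component of the special fiber.
\item A \emph{residue disc} is the set of points specializing to a given smooth point of a semistable fiber. The group of roots of unity is $\boldsymbol\mu$.
\end{enumerate}

\section{Degenerations}
In this section, $S$ is a smooth projective complex curve and $C/\CC(S)$ is a non-isotrivial semistable curve of genus two.

\subsection{Necks}
Fix a point of $S$ with local parameter $t$. In the dual graph of the stable fiber, a node $\xi\xi'=t^\ell$ is an edge of length $\ell$. A separating edge is a \emph{bridge}. We call a nonseparating edge, or the corresponding annulus $0<\ord\xi<\ell$, a \emph{neck}. The complement of the necks is the \emph{center}. A graph with necks has one loop or two loops, in each case with or without a bridge, or else it is the \emph{theta graph}, with two vertices joined by three edges.

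On a neck we choose $\xi$ so that $\iota$ acts by $\xi\mapsto t^\ell/\xi$. The points $\xi=\pm t^{\ell/2}$ are Weierstrass points. We represent a pair in the neck by a point with $s:=\ord\xi\le\ell/2$, and call $s$ its \emph{depth}. The pair is at the \emph{midpoint} if $s=\ell/2$.

Consider a generator of the module of regular differentials with period zero around the neck. Its integral from a Weierstrass point of the neck has the form
\begin{equation}\label{eq:y}
y=\sum_{n\ge1}v_n(t)\bigl(\xi^n-t^{n\ell}\xi^{-n}\bigr).
\end{equation}
If $n$ is the first index minimizing $\ord v_n$, then $dy$ has $2n$ zeros in the neck. Hence $n=1$. It follows that $y$ vanishes only at the two Weierstrass points, that it is injective on $\ord\xi<\ell/2$, and that
\begin{equation}\label{eq:ylead}
y=v_1\xi\,(1+o(1))\quad(s<\ell/2),\qquad
y=v_1t^{\ell/2}\bigl(T-T^{-1}+o(1)\bigr)\quad(\xi=t^{\ell/2}T,\ s=\ell/2).
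\end{equation}

\begin{lemma}\label{lem:torsneck}
A neck contains at most one torsion pair.
\end{lemma}

\begin{proof}
Let $\beta\in H_1(C_t,\QQ)$ be a class whose periods are bounded as $t\to0$ and satisfy $\int_\beta dy\to0$. Boundedness makes $\beta$ invariant under monodromy, so it is a rational homology class of the semiabelian special fiber of $J$. By the second condition, it lies in the Lie algebra of the subtorus defined by the vanishing cycle of the neck. Thus $\beta$ is a multiple of that cycle, and $\int_\beta dy=0$.

For a torsion point $P$ of depth $s$, integration from $W$ to $P$ inside the neck is integration over a rational class. The period of a regular differential is its residue times $(s-\ell/2)\log t$, plus a bounded term. If $s=\ell/2$, the preceding paragraph gives $y(P)=0$, which is impossible. For two torsion points, it gives $(\ell/2-s')y(P)=(\ell/2-s)y(P')$. By \eqref{eq:ylead}, we get $s=s'$ and then $P=P'$.
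\end{proof}

\subsection{Totally degenerate fibers}\label{ss:theta}
Suppose that the graph has two loops or is the theta graph. We use the standard uniformization of $J$ and of its theta divisor \cite{Fay,Mum72}. There are functions $q_1,q_2,q_3$ of $t$, of orders $\ell_1,\ell_2,\ell_3$, such that $J$ is the quotient of the torus with homogeneous coordinates $(u_1:u_2:u_3)$ by the periods $(q_j^{n_j})_j$ with $\sum n_j=0$. A translate of $C$ is the zero set of
\begin{equation}\label{eq:Theta}
\Theta=\sum_{n_1+n_2+n_3=1}\ \prod_j u_j^{n_j}q_j^{n_j(n_j-1)/2}
=\sum_j u_j+\sum_jq_j\frac{u_1u_2u_3}{u_j^2}+\cdots.
\end{equation}
For the theta graph, the $\ell_j$ are the edge lengths. For two loops, $\ell_3=0$, and there is a bridge exactly when $q_3(0)=1$. The function $q_3$ is not identically $1$, since $\Theta$ would then factor.

A pair in the center has a representative whose three coordinates have the same order. For the theta graph, this selects one of the two components exchanged by $\iota$. In neck $j$, the order of $u_j$ exceeds that of the other two coordinates by $s$, and $y=\log(-u_{j+1}/u_{j+2})$, with indices modulo $3$. The points with $[P]=0$ are those of the form
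\begin{equation}\label{eq:tors}
u_j\in\boldsymbol\mu\, q_j^{f_j},\qquad f_j\in\QQ,\qquad f_1+f_2+f_3=1/2.
\end{equation}
The position of the point on the graph determines the $f_j$. For the theta graph, put $p_0=(2\sum\ell_j^{-1})^{-1}$. Then $f_i\ell_i=p_0$ in the center, while in neck $j$ we have
\begin{equation}\label{eq:p}
f_i\ell_i=p(s):=p_0(1-2s/\ell_j)\qquad(i\ne j).
\end{equation}
For two loops, $f_3=1/2$ in the center and $f_3=1/2-s/\ell_j$ in neck $j$. We often use the following fact about triangles.
\begin{equation}\label{eq:triangle}
\parbox{0.82\textwidth}{A point of the line $\bar u_1+\bar u_2+\bar u_3=0$ is determined up to complex conjugation by $(|\bar u_1|:|\bar u_2|:|\bar u_3|)$.}
\end{equation}

\subsection{Intersection numbers}
We work on the minimal regular model. Let $\lambda$ be the degree of the Hodge bundle, and let $\delta_0$ and $\delta_1$ be the total lengths of the necks and of the bridges over all fibers. Then $\lambda>0$ and, by \cite{Mum83},
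\begin{equation}\label{eq:mumford}
10\lambda=\delta_0+2\delta_1.
\end{equation}
For a non-Weierstrass section $P$, put $\kappa(P)=-(P\cdot P)$ and $I(P)=(P\cdot\iota P)$, and let $s(P)$ be the sum of its depths. Thus $\kappa(P)$ is the degree of the relative dualizing sheaf on $P$.

Let $\langle P,P'\rangle$ be half the N\'eron--Tate pairing of $P-\iota P$ and $P'-\iota P'$. The usual expression of this pairing by intersection numbers \cite{Zha} reads
\begin{equation}\label{eq:odd}
\langle P,P'\rangle=(P\cdot\iota P')-(P\cdot P')-G(P,P'),
\end{equation}
where $2G$ is the sum of the resistance pairings of these two divisors on the dual graphs. Two central points contribute $\pm p_0$ to $G$ on a theta graph, according as they lie on the same vertex or not. They contribute $0$ on any other graph. A point of depth $s$ in a loop contributes $s(1-2s/\ell)$ to $G(P,P)$.

\begin{lemma}\label{lem:int}
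We have $3\kappa(P)=\lambda+\delta_1+s(P)+I(P)$. If $P,P'$ belong to distinct pairs and are central in every fiber, then
\[
\kappa(P)-I(P)+\kappa(P')-I(P')+2(P\cdot P')+2(P\cdot\iota P')=2d(P,P'),
\]
where $d(P,P')$ is the sum of their distances along bridges.
\end{lemma}

\begin{proof}
The Wronskian of a basis of regular differentials is a section of the cube of the dualizing sheaf, twisted by the inverse determinant of the Hodge bundle. Its horizontal divisor is the sum of the Weierstrass sections, which meets $P$ with multiplicity $I(P)$.

Let $b\ge0$ be the length of the bridge in a given fiber. The Wronskian has order $b$ on the center. Indeed, if $b=0$, the canonical map is nonconstant on each component. If $b>0$, then at distance $r$ along the bridge the two basic differentials have orders $r$ and $b-r$, and their ratio has nonconstant leading coefficient. By \eqref{eq:y}, the order increases by $s$ at depth $s$ in a neck. This proves the first formula.

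The second formula says that the principal divisor $P+\iota P-P'-\iota P'$ has height zero. Its total resistance pairing with itself is $4d(P,P')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geom}]
We must show that the number $k$ of torsion pairs is at most $5$. Distinct torsion sections are disjoint. If some fiber has the theta graph, its center contains at most two torsion pairs, by \eqref{eq:tors} and \eqref{eq:triangle}. Its necks contain at most three, by Lemma~\ref{lem:torsneck}.

Suppose that there is no such fiber. For torsion $P$, \eqref{eq:odd} and Lemma~\ref{lem:int} give $\lambda+\delta_1=3G(P,P)-s(P)$. A loop containing $P$ contributes $2s-6s^2/\ell\le\ell/6$ to the right side. Summing over the pairs and using Lemma~\ref{lem:torsneck}, we obtain $k\lambda\le\delta_0/6\le 5\lambda/3$. Hence $k\le1$.
\end{proof}

\section{Simple Jacobians}
This section is devoted to the following statement.

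\begin{prop}\label{prop:simple}
Let $K$ be the function field of a complex surface. Let $C/K$ be a curve of genus two with generically finite moduli map and geometrically simple Jacobian, and let $Q\in J(\bar K)$ be non-torsion. At most eight pairs satisfy $[P]\in\End^0(J)\,Q$.
\end{prop}

Since there are two moduli, $\End^0(J)$ is $\QQ$ or a real quadratic field.

\subsection{Trivial endomorphism algebra}
We use Buium's theorem \cite{Bui} (see also \cite{Hru}): over a differentially closed field of characteristic zero, a curve of genus at least two that does not descend to the constants has finite intersection with every finite-dimensional differential algebraic subgroup of its Jacobian.

\subsubsection*{The differential equations}
Write $C$ as $Y^2=f(X)$, where $f$ is a sextic with roots $e_j$. Choose an $\iota$-anti-invariant differential $\eta_Q$ of the third kind whose residue divisor represents $2Q$. For a derivation $D$ of $\bar K/\CC$, its Gauss--Manin derivative is a class $\mu_D\in H^1_{\rm dR}(C)$. We represent it as $G_D(X)\,dX/(2Y^3)$, with $\deg G_D\le7$ and $G_D$ linear in $D$.

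Let $P$ have abscissa $x$, and suppose that $[P]=aQ$. Adding a rational multiple of a logarithmic differential to $a\eta_Q$ gives
\[
\eta=\frac{N(X)\,dX}{(X-x)Y},\qquad \deg N\le2,\qquad N(x)\ne0,\qquad \nabla_D\eta=a\mu_D.
\]
Let $D$ act on coefficients. The last equation says that $D\eta-aG_D\,dX/(2Y^3)$ is the differential of $M_D(X)/((X-x)Y)$, for some $M_D$ of degree at most $4$. Comparing poles, this is equivalent to
\begin{gather}
M_Df'\equiv N\,Df+a(X-x)G_D\pmod f,\qquad Dx=-M_D(x)/N(x),\label{eq:M}\\
DN=M_D'-\frac{M_D+N\,Dx}{X-x}+\frac{N\,Df+a(X-x)G_D-M_Df'}{2f}.\label{eq:DN}
\end{gather}
Let $\xi_D(N)=\sum_jN(e_j)De_j/f'(e_j)$ be the Kodaira--Spencer functional. The congruence in \eqref{eq:M} has a solution of degree at most $4$, which is then unique, exactly when
\[
c_D:=\xi_D(N)-a\sum_j\frac{(e_j-x)G_D(e_j)}{f'(e_j)^2}=0.
\]
The $\xi_D$ span a plane, whose annihilator is spanned by a quadratic polynomial $n$. The conditions $c_D=0$ therefore give $N=aV_x+bn$, where $b$ is a free parameter and $V_x$ has degree at most one in $x$.

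The points $(x;a:b)$ form the blow-up $\calS$ of $\PP^2$ at a point. Let $L$ be the class of a line, $F$ the class of a fiber of $x$, and $E=\{a=0\}$ the exceptional curve, of class $L-F$. The divisor $\calN=\{N(x)=0\}$ has class $L+2F$ and does not contain $E$.

Equations \eqref{eq:M} and \eqref{eq:DN}, with $Da=0$, define along $\calS$ a lift $\calX_D$ of $D$ to the space of all $(x;N:a)$. Its polar divisor is at most $\calN$. This also holds at $x=\infty$, because the construction does not depend on the coordinate $X$. Our pairs give solutions of all the $\calX_D$, lying outside $\calN$ and having distinct abscissas. Moreover,
\begin{equation}\label{eq:base}
N(x)\calX_D=0\quad\text{at every point of }\calN\text{ with }f(x)=0,
\end{equation}
because $M_D(x)=0$ there.

Suppose that the poles of all the $\calX_D$ are bounded by $\calN'\le\calN$. The \emph{normal equations} $\calX_D(c_{D'})$ are sections of $\mathcal O(L+\calN')$ that vanish at our solutions. Let $Z\not\subseteq\calN$ be an irreducible curve, not a fiber, on which they all vanish.

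For $D\ne0$, the field $\calX_D$ is not tangent to $Z$. Otherwise it would have infinitely many solutions on $Z$ in a differential closure of $(\bar K,D)$. The corresponding points $P-\iota P$ would lift to points of the universal vector extension of $J$ whose derivative is a constant multiple of $\mu_D$. Such points form a finite-dimensional group, so this contradicts Buium's theorem. Consequently $Z\ne E$, and
\begin{equation}\label{eq:tang}
\text{the tangency equation has at most }Z\cdot(Z+\calN')\text{ zeros on }Z.
\end{equation}
In particular, some normal equation is nonzero.

We \emph{mark} our solutions. We also mark one point of $\calN'$ above each $e_j$ at which $\calN'$ and $\calN$ agree locally. By \eqref{eq:base}, the normal and tangency equations vanish at all marked points. We count the abscissas of marked points, so that a fiber contributes at most one.

\subsubsection*{Case 1: $\calN$ contains two fibers, counted with multiplicity}
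Then $n(x)$ divides $V_x(x)$. After a change of $b$, we have $V_x=(X-x)g(X)$ with $\deg g\le1$. Subtracting $g\,dX/Y$ from $\eta_Q$ makes $V_x=0$. Then each $\mu_D$ is holomorphic, and we may take $G_D$ divisible by $f$. Now $M_D$ is $b$ times a fixed polynomial, so we may take $\calN'=\{n(x)=0\}$, of class $2F$.

Consider the divisor of a nonzero normal equation. On each component $Z$ that is not a fiber and is not in $\calN$, either another normal equation is nonzero or \eqref{eq:tang} applies. So every component contributes at most $Z\cdot(L+2\calN')$ abscissas. The total is at most $(L+2F)\cdot(L+4F)=7$.

\subsubsection*{Case 2: $\calN$ contains exactly one fiber, and it lies above some $e_j$}
By \eqref{eq:base}, we may take for $\calN'$ the other component, of class $L+F$. There are five extra marked points on it, and $5\le\calN'\cdot(L+2\calN')$. The same count gives at most $(2L+F)\cdot(3L+2F)=13$ abscissas. This leaves at most eight pairs.

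\subsubsection*{Case 3: the remaining case}
Take $\calN'=\calN$, so that there are six extra marked points. We claim that the normal equations span a space of dimension at least three. At a point of $\calN$ with $a=1$, write $N=(X-x)g$. For $\deg r\le1$, put
\[
\Phi_D(r)=\xi_D(rg)-\sum_jr(e_j)G_D(e_j)/f'(e_j)^2.
\]
Lagrange interpolation in \eqref{eq:M} gives $M_D(x)=f(x)\Phi_D(1)$. Hence, at this point,
\[
N(x)\calX_D(c_{D'})=f(x)\,\Phi_D(1)\,\Phi_{D'}(1).
\]
For all but at most two directions $D$, the form $(r,g)\mapsto\xi_D(rg)$ is nondegenerate, so there is a $g$ with $\Phi_D=0$. For $D'$ independent of $D$, we have $\Phi_{D'}\ne0$, since we are not in Case~1. Its kernel is spanned by some $X-x$. We obtain a point of $\calN$ at which the covector $\Phi_\bullet(1)$ is nonzero and kills $D$. Only finitely many points of $\calN$ have $f(x)=0$, and the squares of three pairwise independent covectors are independent. The claim follows.

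Let $Z=eL-mE$ be the fixed part of the normal equations, whose class is $4L-2E$. Its components are nef, since $E$ is not one of them. The moving part has at least three sections, so $e\le2$ or $(e,m)=(3,2)$. A component $Z_0\subseteq\calN$ that is not a fiber satisfies $Z_0\cdot(Z_0+\calN)\ge7$, and it carries at most six marked points. By \eqref{eq:tang}, the number of marked abscissas is therefore at most
\[
Z\cdot(Z+\calN)+(4L-2E-Z)^2=2e^2-5e+12-2m(m-1)\le12.
\]
This leaves at most six pairs.

\subsection{Real multiplication}
Now let $R=\End^0(J)$ be real quadratic. The closure of the family in $\mathcal A_2$ is the image of a Hilbert modular surface. It has finite Satake boundary, so it contains complete curves. Since $\mathcal M_2$ is affine, it meets the divisor of products in a curve. We work at a general point of a divisor $\{t=0\}$ above this curve.

There $J$ specializes to $E\times E'$, where $E$ and $E'$ are isogenous and nonconstant. The field $R$ preserves neither factor, so neither coordinate axis of the Lie algebra is an eigenline. Let $\tau,\tau'$ be the diagonal entries of the period matrix and $2\pi i\eps$ the off-diagonal entry. With $\theta$ the odd Jacobi theta function, the equation of $C$ is
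\begin{equation}\label{eq:prod}
\sum_{j\ge0}\frac{\eps^j}{j!}\,\theta^{(j)}(z,\tau)\,\theta^{(j)}(z',\tau')=0.
\end{equation}
Put $\psi=\theta'/\theta$. Near $E\smallsetminus\{0\}$, this gives
\begin{equation}\label{eq:nearE}
z'=-\eps\,\psi(z)+O(\eps^2).
\end{equation}
A torsion point specializing into $E$ has coordinates $(a+b\tau,2\pi i b\eps)$ with $a,b\in\QQ$. We attach to it the Eisenstein series $Z_{a,b}(\tau)=\psi(a+b\tau)+2\pi ib$.

\begin{lemma}\label{lem:eis}
For $d\le2$, a $\QQ$-vector space of dimension $d$ contains $Z_{a,b}$ for at most $d^2$ classes $\pm(a,b)\in(\QQ/\ZZ)^2$ of order greater than $2$.
\end{lemma}

\begin{proof}
Take $0\le b\le1/2$, and put $q=e^{2\pi i\tau}$ and $\zeta=e^{2\pi ia}$. If $0<b<1/2$, then $Z_{a,b}/2\pi i=b-\frac12-\zeta q^b+\cdots$. If $b=1/2$ or $b=0$, its nonconstant part is
\[
-\sum_{m\ge1}(\zeta^m-\zeta^{-m})\frac{q^{m(1-b)}}{1-q^m}.
\]
Thus the first nonzero exponent determines $b$, and at most $d$ values of $b$ occur. For fixed $b$, any three of the series are independent over $\QQ$. Indeed, three points of a circle are not collinear, and the sequences $(\sin m\vartheta)_m$ with $0<\vartheta<\pi$ are independent.
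\end{proof}

By \eqref{eq:nearE} and the case $d=0$, no pair is torsion. Write $[P]=\alpha Q$ with $\alpha\in R^\times$.

\subsubsection*{The specialization of $Q$ is not torsion}
The $\alpha$ for which $\alpha Q$ specializes into $E$ modulo torsion form a proper subspace of $R$, as $R$ does not preserve $E$. So the points specializing into $E$ are, modulo torsion, rational multiples of one point. By \eqref{eq:nearE}, their specializations satisfy
\[
z=rz_0(\tau)+a+b\tau,\qquad \psi(z)+2\pi ib=r\delta(\tau),
\]
with $r,a,b\in\QQ$, $r\ne0$, and with $z_0,\delta$ independent of the point.

Let a dot denote $2\pi i\,d/d\tau$. Put $u=\psi'(z)$, $u'=\psi''(z)$ and $Z=\dot z+\psi(z)$. Then $u'^2=c(u)$, where $c$ is a cubic with simple roots and leading coefficient $-4$. The heat equation gives
\begin{gather*}
Z=rA,\qquad Zu+u'/2=rB,\\
\dot u=Zu'+c'(u)/4+u^2,\qquad \dot u'=Zc'(u)/2+\bigl(c''(u)/4+3u\bigr)u',
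\end{gather*}
where $A=\dot z_0+\delta$ and $B=\dot\delta$. Here $u'\ne0$, since $z$ is not torsion.

If $A=0$, then $\dot B/B=c''(u)/4+3u$ determines $u$. Otherwise put $e=B/A$. Then $Z=-u'/(2(u-e))$, and logarithmic differentiation gives
\[
\frac{\dot A}{A}=\frac{c(e)}{2(u-e)^2}+\frac{\dot e-e^2}{u-e}+e.
\]
If $c(e)=0$, then $e$ is the value of $\psi'$ at a half-period, so $\dot e-e^2=c'(e)/4\ne0$. In all cases there are at most two values of $u$, and $u$ determines the pair. The same holds on $E'$, so there are at most four pairs.

\subsubsection*{The specialization of $Q$ is torsion}
We may assume that $Q$ has a logarithm $\nu$ of positive order. Each point is a torsion point plus $\alpha\nu$. The subspace
\[
\calK_0=\{\alpha\in R:\ord(\alpha\nu)_2>\ord\nu\}
\]
is proper, because no axis is an eigenline. Let $\calK$ be the subspace on which $(\alpha\nu)_2=O(\eps)$, and let $\varpi(\alpha)$ be the value of $-(\alpha\nu)_2/\eps$ at $t=0$. A point specializing to $a+b\tau\ne0$ on $E$ satisfies $\alpha\in\calK$ and $\varpi(\alpha)=Z_{a,b}$.

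By \eqref{eq:nearE}, the values of $\alpha$ in one residue disc differ by elements of $\calK_0$, so the points are collinear. Away from half-periods we have $\psi''\ne0$, so such a disc contains at most two points. In the disc of a Weierstrass point, $\alpha$ itself lies in $\calK_0$. The slope of the line $\calK_0\nu$ then determines the half-period, because $\psi'$ separates them. It also determines the pair, because $\psi'''\ne0$ there. So these three discs contain at most one pair altogether.

If $\varpi$ is injective, each disc contains at most one point, and Lemma~\ref{lem:eis} leaves at most $(\dim\calK)^2$ pairs on $E\smallsetminus\{0\}$. If it is not, there are at most three pairs, and at most one when $\dim\calK\le1$. The same holds on $E'$. This gives the bound eight unless some point specializes to the node.

Suppose that one does. Such a point is $(z,z')=\alpha\nu$ with $zz'=-\eps(1+o(1))$. Hence $\ord\eps\ge2\ord\nu$ and $\calK\subseteq\calK_0$, so at most two pairs lie away from the node. We show that at most four lie at the node.

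Each line of $R$ carries at most one of them. If $\ord\eps>2\ord\nu$, they lie on $\calK_0$ or on its analogue for $z$. If $\bar\nu$ is an eigenvector of $R$, the value of $zz'$ determines $\alpha^2$. In the remaining case, reduction of $(z,z')/\sqrt\eps$ is a linear isomorphism from $R$, after extension of scalars, onto the plane. The points reduce to $(\xi,-1/\xi)$, and distinct pairs have distinct $\xi^2$.

Regard the quadratic forms in $\alpha$ as functions on the set of pairs. They form a space defined over $\QQ$. This space contains the constants, as its reduction does. Since $z\psi(z)=1-\eta z^2-g_2z^4/60+\cdots$ for some $\eta=\eta(\tau)$, equation \eqref{eq:prod} shows that
\[
g_2(\tau)z^4+g_2(\tau')z'^4=\text{constant}+\text{quadratic form in }(z,z')+O(\eps^3),
\]
with coefficients independent of the point. Divide by $\eps^2$ and reduce. On our pairs, $g_2(\tau)\xi^4+g_2(\tau')\xi^{-4}$ is then a linear combination of $\xi^2$, $1$ and $\xi^{-2}$. As $g_2\ne0$, this allows at most four values of $\xi^2$. Proposition~\ref{prop:simple} is proved. \qed

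\section{Split Jacobians}
We return to the setting of Section~2.

\begin{prop}\label{prop:split}
Let $K=\CC(S)$, and let $C/K$ be a non-isotrivial curve of genus two. Let $B$ be an elliptic curve over $\bar K$, and let $Q\in B(\bar K)$ be non-torsion. At most eight pairs satisfy $[P]\in\Hom^0(B,J)\,Q$.
\end{prop}

In this section, all pairs are assumed to satisfy this condition. By Theorem~\ref{thm:geom}, we may assume that $\Hom^0(B,J)\ne0$. Its dimension is at most two, because $J$ is not isotrivial. A neck is \emph{occupied} if it contains a pair.

We use the following consequence of \cite[Thm.~7]{CJ}.
\begin{equation}\label{eq:sine}
\parbox{0.82\textwidth}{A set of rational multiples of $\pi$ in $(0,\pi)$ whose sines have rational ratios is contained in some $\{\vartheta,\pi-\vartheta\}$ or in $\{\pi/6,\pi/2,5\pi/6\}$.}
\end{equation}

\subsection{A global inequality}

\begin{lemma}\label{lem:global}
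Proposition~\ref{prop:split} holds if no neck of any fiber is occupied.
\end{lemma}

\begin{proof}
Suppose that there are nine pairs. Let $\gamma$ be the sum of the numbers $p_0$ over the theta fibers, so that $\gamma\le\delta_0/18$. Put
\[
H=\frac{\lambda+\delta_1}{3}-\gamma=\frac{\delta_0}{30}+\frac{2\delta_1}5-\gamma.
\]
Then $\delta_1-\gamma\le5H/2$. By \eqref{eq:odd} and Lemma~\ref{lem:int}, we have $|P|^2:=\langle P,P\rangle=H+\frac43I(P)$, and
\[
0\le8(P\cdot P')=4d(P,P')-4G(P,P')-6H-4\gamma+|P|^2+|P'|^2-4\langle P,P'\rangle.
\]
For three points from distinct pairs, the three distances $d$ have sum at most $2\delta_1$, and the three values of $G$ have sum at least $-\gamma$. Therefore
\begin{equation}\label{eq:three}
\sum_{i<j}\bigl(4\langle P_i,P_j\rangle-|P_i|^2-|P_j|^2\bigr)\le8(\delta_1-\gamma)-18H\le2H.
\end{equation}

We next bound $I(P)$. Choose an isogeny $J\to E\times E'$ such that $[P]$ maps to zero in $E\otimes\QQ$. Let $\omega,\omega'$ be the induced differentials on $C$, and let $\lambda_E,\lambda_{E'}$ be the Hodge degrees, whose sum is $\lambda$. After discarding at most one pair, we may assume that $\omega'(P)\ne0$. Indeed, either $J$ is isogenous to $B^2$ and $E'$ can be varied, or one choice serves for all pairs. Thus $\kappa(P)\ge\lambda_{E'}$.

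Where $P$ meets $\iota P$, it also meets a Weierstrass section $W$. Take a local coordinate $z$ with $z\circ\iota=-z$. The odd series $\int_W\omega$ vanishes at $P$, since a torsion section of $E$ that meets zero is zero. So it is divisible by $z(z^2-z(P)^2)$. It is not divisible by $z(z^2-z(P)^2)^2$, since $\omega$ has only two zeros. Hence $\omega(P)$ is a nonzero multiple of $z(P)^2$.

Thus, if $I(P)>0$, we have $\kappa(P)\ge\lambda_E+2I(P)$. Adding the two bounds and using Lemma~\ref{lem:int}, we obtain
\[
\tfrac43I(P)\le\tfrac35\delta_1-\tfrac1{30}\delta_0\le\tfrac35(\delta_1-\gamma)\le\tfrac32H.
\]
So eight pairs satisfy $H\le|P|^2\le5H/2$. By Theorem~\ref{thm:geom}, we have $H>0$.

These pairs give sixteen nonzero vectors in a Euclidean plane, and three of them lie in a sector of angle $\pi/4$. For $a,b\in[1,\sqrt{5/2}]$, we have $2\sqrt2\,ab-a^2-b^2\ge2\sqrt2-2$; by concavity in each variable, it suffices to check the corners. Since $3(2\sqrt2-2)>2$, this contradicts \eqref{eq:three}.
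\end{proof}

From now on, we fix a fiber with an occupied neck and count all the pairs in that fiber.

\subsection{Squares of elliptic curves}\label{ss:square}
Suppose that $J$ is isogenous to $B^2$. The fiber is totally degenerate. Choose $t$ so that the Tate parameter of $B$ is a power of $t$. Then every $q_j$ lies in $\boldsymbol\mu t^\QQ$, so there is no bridge. After adding a torsion point, $Q$ has a Tate coordinate $w$ of order zero. Our points have the form $u_j\in\boldsymbol\mu\,t^\QQ w^{a_j}$ with $a_j\in\QQ$.

In an occupied neck, $y(P)$ is nonzero and has positive order. So $\bar w\in\boldsymbol\mu$, and we may write $w=e^\eps$ with $\ord\eps>0$. All leading coefficients $\bar u_j$ are now roots of unity.

Two of our points in one residue disc, Weierstrass points included, differ by $(w^{a_j-a'_j})_j$. Some nontrivial character of the torus takes the same value at both, so its logarithmic differential has a zero in that disc. In a neck, this happens only for multiples of $dy$ and only in the discs $\bar T=\pm i$ at the midpoint. Each of these discs contains at most two points, since $y$ has degree two there.

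In a neck, $y(P)\in\QQ\eps$, so all its pairs have the same depth. Away from the midpoint, \eqref{eq:ylead} leaves two opposite values of $\bar\xi$, hence at most two pairs. At the midpoint, write $\bar T=e^{i\vartheta}$ with $0<\vartheta<\pi$. By \eqref{eq:sine}, there are at most four pairs.

\subsubsection*{Two loops}
The center reduces to
\[
1+XY+c(X+Y)=0,\qquad (X,Y)=\sqrt{q_3}\,(u_1,u_2)/u_3,\qquad c=\bar q_3^{-1/2}\ne\pm1.
\]
A vanishing sum of four roots of unity splits into two vanishing sums of two. So every central point reduces to one of the Weierstrass points $\pm(1,-1)$. There the ratio $d\log X:d\log Y$ is $((c+1)/(c-1))^{\pm1}$, which is not real. So no character is critical there, and the center contains no pair. The total is at most eight.

\subsubsection*{The theta graph}
Central points reduce to $(1:\zeta_3^{\pm1}:\zeta_3^{\mp1})$, where $\zeta_3=e^{2\pi i/3}$. No character is critical there, so the center contains at most two pairs. It remains to exclude three pairs at the midpoint of a neck, say neck $3$.

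Write $u=(e^{y/2}:-e^{-y/2}:\sqrt{q_3}\,T)$, with $y=a\eps$, $T=e^{i\vartheta+b\eps}$ and $a,b\in\QQ$. Let $q$ be whichever of $q_1,q_2$ has smaller order. Grouping the terms of \eqref{eq:Theta} by $n_3$ gives
\[
\theta_0(y)+\sqrt{q_3}\bigl(T\theta_1(y)-T^{-1}\theta_1(-y)\bigr)=O(q\eps^4).
\]
Here $\theta_0(y)=2\sinh(y/2)+O(q^2)$ is odd, and $\theta_1(y)=1-q_2e^y-q_1e^{-y}+O(q^2)$. Thus
\[
\log\theta_1=c_0+c_1y+c_2y^2+O(qy^3),\qquad c_1=q_1-q_2+o(q),\qquad c_2=-\tfrac12(q_1+q_2)+o(q).
\]
It follows that
\[
\Psi=\log\frac{\sinh(i\vartheta+b\eps+c_1a\eps)}{\sinh(a\eps/2)}+c_2a^2\eps^2
\]
has the same value at all the points, up to $o(q\eps^2)$. For two points with the same $a$, the error is $O(q\eps^3)$. If they also have the same $\vartheta$, it is $O(q\eps^4)$, because the error is analytic in $T$.

Suppose that there are three pairs. Then one has $\vartheta=\pi/2$ and one has $\sin\vartheta=1/2$, and $a$ is proportional to $\sin\vartheta$. The terms of order $\eps$ in $\Psi$ show that $b=0$ whenever $\sin\vartheta=1/2$. Moreover, either $\pi/6$ and $5\pi/6$ both occur, or $\pi/2$ occurs twice with different values of $b$. In both cases, comparing these two points gives $c_1=O(q\eps^2)$. Hence $c_2$ has the order of $q$.

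Now compare a point with data $(2a,b,\pi/2)$ and a point with data $(a,0,\vartheta)$. We get
\[
\log\frac{\cosh(b\eps)}{\cosh(a\eps/2)}=-3c_2a^2\eps^2+o(q\eps^2).
\]
The left side is zero or has the order of $\eps^2$, while the right side has the order of $q\eps^2$. This contradiction settles the case of squares.

\subsection{Counting with a differential operator}\label{ss:operator}
We may now regard $B$ as a subvariety of $J$ and write $[P]=\alpha Q$ with $\alpha\in\End^0(B)$. All our points map to torsion points of $E=J/B$. Let $\omega$ be the differential on $C$ coming from $E$.

If $\omega$ has period zero around a neck, it is a multiple of $dy$. Then $y(P)=0$ for our points in that neck, so the neck is unoccupied. Hence $E$ has multiplicative reduction. Choose $t$ so that its Tate parameter is a power of $t$, and write $\omega=d\log U$, where $U$ is the Tate coordinate. Then $U(P)\in\boldsymbol\mu t^\QQ$.

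Rescale $U$ by a power of $t$ to make it a unit on the center. Lift $t\,d/dt$ to the derivation $D$ with $DU=0$. Then $(Dg)(P)=D(g(P))$ at our central points. On a neck where $\omega$ has nonzero period, we take for $\xi$ a root of $U$, suitably normalized. Then $D\xi=0$ and $\xi(P)\in\boldsymbol\mu t^s$.

Let $h$ be an integral of a regular differential that forms a basis with $\omega$. Let $\calV$ be an $r$-dimensional space of holomorphic germs in $t$ containing the constants, the periods of $h$ on the center, and the values of $h$ at central Weierstrass points. Call the orders of its nonzero elements the \emph{exponents}. The monic operator $\calL$ of order $r$ in $D$ with kernel $\calV$ satisfies $\ord\calL g\ge\ord g$ for germs $g(t)$, with equality unless $\ord g$ is an exponent. Put $F=\calL h$. For each neck $e$, let $\pi_e$ be the pole order of $\bar F$ at the corresponding node.

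\begin{lemma}\label{lem:count}
Assume that $\omega$ has nonzero period around every neck, and let $2k$ be the number of central Weierstrass points.
\begin{enumerate}
\item If $F\ne0$, at most $2r-1-k+\sum_e\pi_e$ central pairs satisfy $h(P)\in\calV$.
\item We have $\pi_e\le\ord F/\ell_e$.
\item If $\ord v_n=\ord v_1$ on $e$, and $\ord v_1+n\ell_e$ is not an exponent, then $\pi_e\le n$ and $\ord F\le\ord v_1+n\ell_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $F\omega^{2r-1}$ is regular on the center. It vanishes at the points in question and at the Weierstrass points. Since $\omega$ has two zeros, the argument principle and the symmetry $\iota$ give (1). In a neck, $h$ is a unit multiple of $y$, plus a constant multiple of $\log\xi$, plus a function of $t$. By \eqref{eq:y}, its coefficient of $\xi^{-n}$ has order $\ord v_n+n\ell_e$. This gives (2) and (3).
\end{proof}

We also need the behavior of $h$ in a \emph{critical disc}, that is, a central residue disc containing a zero of $\omega$. In a suitable coordinate $\chi$, the function $\log U$ minus a complex constant equals $\chi^2-A$ or $\chi^3-A\chi$, with $\ord A>0$. The second form occurs when the disc contains a Weierstrass point. Our non-Weierstrass points in the disc satisfy $\chi^2=A$. They give at most two pairs in the quadratic case and at most one in the cubic case. A noncritical disc contains at most one of our points.

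On the boundary of the disc, write the same function as $\chi_0^2$ or $\chi_0^3$. Then $D\chi_0=0$. With $x=A/\chi_0^2$, we have, respectively,
\[
\chi/\chi_0=(1+x)^{1/2},\qquad \chi/\chi_0=1+x/3-x^3/81+x^4/243+\cdots.
\]
Since $dh/d\chi$ is a unit, we obtain the following.
\begin{equation}\label{eq:crit}
\parbox{0.82\textwidth}{Let $n\in\{1,3,4\}$, or let $n=2$ in the quadratic case. If $n\ord A$ is not an exponent, then $\ord F\le n\ord A$.}
\end{equation}

\subsection{One loop}
Here $B$ has good reduction. There is no bridge: otherwise $B$ would specialize to the elliptic component and have degree one, and $J$ would be a product of polarized elliptic curves. Let $h$ be the integral, from a central Weierstrass point, of the differential with period zero around the neck and with periods $1,\tau$ on the center.

Since the neck is occupied, $Q$ specializes to a torsion point. We may assume that its logarithm $\nu$ has positive order. In the neck we have $y(P)=\alpha\nu$, so all pairs there have depth $s=\ord\nu$. By \eqref{eq:ylead} and \eqref{eq:sine}, there are at most three of them if $\End^0(B)=\QQ$. There are at most six in any case, since an imaginary quadratic field has at most six roots of unity.

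Apply Lemma~\ref{lem:count} with $\calV=\langle1,\tau,\nu\rangle$ and $k=2$. If $\tau$ is constant, then $r=2$ and $\pi_e\le1$. This gives at most two central pairs, and eight in all.

Otherwise $\End^0(B)=\QQ$, and it suffices to show that there are at most five central pairs. The lemma gives $3+\pi_e$. This is at most four unless the exponents are $0,s,\ell$, which we now assume. If $\ord A<\ell$, apply \eqref{eq:crit} with $n=1$ when $\ord A\ne s$, and with $n=3$ or $4$ when $\ord A=s$. We get $\ord F\le2\ell$, so $\pi_e\le2$, as required.

Suppose that $\ord A\ge\ell$. The principal parts of $Dh$ at the nodes and at the critical discs are then $O(t^\ell)$. It follows that $Dh=O(t^\ell)$. Otherwise its leading coefficient would be an odd entire function of $h$, with period $1$ and with a constant increment under $\tau(0)$, and hence zero. In particular $D\tau=O(t^\ell)$.

As $s<\ell$, every central point outside the critical discs now has $\alpha=0$. If $\ord A>\ell$, the same holds inside them, because $\ord\chi(P)>s$. Theorem~\ref{thm:geom} then gives at most five central pairs.

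If $\ord A=\ell$, count the torsion pairs using $\calV=\langle1,\tau\rangle$, which has only one nonzero exponent. By \eqref{eq:crit}, we have $\pi_e\le2$ in the quadratic case and $\pi_e\le3$ in the cubic case. Adding the pairs in the critical discs gives at most $3+2$ or $4+1$ central pairs.

\subsection{Necks of totally degenerate fibers}\label{ss:necks}
Now $B$ is a Tate curve and $\alpha\in\QQ$. Let $a\in\ZZ^3$ be the cocharacter of $B$, and put $k_j=a_{j+1}-a_{j+2}$. Up to a power and a factor depending only on $t$, we have $U=\prod u_j^{k_j}$. Let $w$ be the Tate coordinate of $Q$, normalized to have order zero. Our points are the points \eqref{eq:tors} multiplied by $(w^{\alpha a_j})_j$.

For the theta graph, write $q_j\in\boldsymbol\mu\,(t\rho^{\sigma_j})^{\ell_j}$, with a unit $\rho$ and with $\sigma_j\in\QQ$. This is possible because $J$ is isogenous to $E\times B$. Put $m_j=\sigma_{j+1}-\sigma_{j+2}$. If all the $m_j$ vanish, we may take $\rho=1$. For two loops, put $\rho=q_3$. In neck $j$, we then have
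\begin{equation}\label{eq:ylog}
y(P)\equiv\alpha k_j\log w+\beta\log\rho\pmod{2\pi i\QQ},
\end{equation}
where $\beta=p(s)m_j$ for the theta graph and $\beta=\pm(1/2-s/\ell_j)$ for two loops.

For $(x,x')\in\QQ^2$, consider the largest order of a representative of $x\log w+x'\log\rho$ modulo $2\pi i\QQ$. Let $s_1\ge0$ be its minimum. The vectors of larger order form a subspace $\Lambda$, which is zero or a line. In the latter case, we call that order $s_2$. Put $\Lambda_w=\QQ(1,0)$. We call a pair in a neck \emph{deep} if $(\alpha k_j,\beta)\in\Lambda$. The deep pairs of a neck have a common depth, and so do the others.

Let $n_0$ be the least $n\ge2$ with $\ord v_n=\ord v_1$. We compute it on neck $1$, assuming $k_1\ne0$. Discarding the $q_j$ of positive order in \eqref{eq:Theta} gives
\[
\xi=\text{constant}\cdot\frac{e^{\varkappa y}\sinh(y/2)}{1-qe^y},\qquad \varkappa=\frac{k_2-k_3}{2k_1},
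\]
where $q=0$ for the theta graph and $q=q_3$ for two loops. If there is no bridge, put $c=q/(1-q)$. Then
\[
\log(\xi/y)=\text{constant}+(\varkappa+c)y+\tfrac1{24}(1+12c+12c^2)y^2+\cdots.
\]
The roots of $1+12c+12c^2$ are irrational, so $n_0\le3$. For the theta graph, put $\ell_*=\min\ell_j$. The same formulas give
\begin{equation}\label{eq:v2}
(v_2/v_1^2)(0)=-\varkappa,\qquad\text{and}\qquad v_{2n}=O(t^{\ell_*})\ \text{ for all $n$ if }\varkappa=0.
\end{equation}
So on the theta graph $n_0=3$ holds exactly when the other two $k_i$ are equal, which happens for at most one neck. If there is a bridge, then $y$ has leading term $(1-q_3)u/(1+u)$, with $u=u_1/u_3$. In that case $n_0=2$ and $\ord v_1=\ord\log\rho$.

\begin{lemma}\label{lem:necks}
In each neck, the following hold.
\begin{enumerate}
\item At most $n_0-1$ pairs lie at the midpoint, and at most two lie at any given depth.
\item If $\Lambda\ne\Lambda_w$, there is at most one deep pair, and it is not at the midpoint.
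\item If $\Lambda=\Lambda_w$, at most one pair is not deep.
\end{enumerate}
\end{lemma}

\begin{proof}
At the midpoint we have $y(P)\in\QQ\log w$, and $T(P)$ is constant. So our points are zeros of the derivative of $y/\log w$ under $t\,d/dt$ at fixed $T$. Its coefficient of $T^{\pm n}$ has order at least $(n-1)\ell/2$, with equality for $n=n_0$. It therefore has at most $2n_0$ zeros, and these include $T=\pm1$.

At any other depth, $\beta$ is fixed, so the leading coefficients of the $y(P)$ lie on a real line. By \eqref{eq:ylead}, they also lie on a circle and determine $P$. This proves (1). In (2), $\beta$ determines $\alpha$, and $\beta=0$ would give $y(P)=0$. In (3), the leading coefficient of $y(P)$ is that of $\beta\log\rho$.
\end{proof}

On the center, we take for $h$ a rational combination of the $\log u_j$ and $\log\rho$ such that $h(P)\equiv\alpha\log w$. We take $\calV=\langle1,\log w\rangle$. Put $\mu_w=\ord D\log w$, which is the only possible nonzero exponent. Let $\mu$ be the minimum of $\ord D\log\rho$ and the lengths of the necks.

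Suppose that there is no bridge. Differentiating $\Theta=0$ shows that $\ord Dh=\mu$. Indeed, for the theta graph,
\begin{equation}\label{eq:Dh}
Dh=-\frac{p_0(\sum\sigma_ju_j)D\log\rho+\sum\ell_jq_ju_1u_2u_3/u_j^2}{\sum a_ju_j}+o(t^\mu),
\end{equation}
and the terms of the numerator cannot cancel, because their poles differ. The same holds for two loops. Hence
\begin{equation}\label{eq:nonres}
\ord F=\mu\quad\text{if }\mu_w\ne\mu.
\end{equation}

\subsection{Two loops}
If $k_j=0$ for a loop, evaluating $U$ at its Weierstrass points shows that $q_3\in\boldsymbol\mu$. Then there is no bridge, and $s_1>0$ because some neck is occupied.

Suppose that there is no bridge and $s_1>0$. Then $\bar w,\bar q_3\in\boldsymbol\mu$, and the center is empty, exactly as in \S\ref{ss:square}. By Lemma~\ref{lem:necks}, there are at most six pairs.

In the other cases, Lemma~\ref{lem:count} gives at most $2+\pi_1+\pi_2$ central pairs, and $\pi_j\le n_0\le3$. It suffices to show that $\pi_j$ plus the number of pairs in neck $j$ is at most three, for each occupied neck.

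If there is a bridge, then $\ord y(P)>\ord\log\rho$. So all pairs in the neck are deep. If $\Lambda=\Lambda_w$, they lie at the midpoint. Since $n_0=2$, Lemma~\ref{lem:necks} leaves one pair in either case, and $\pi_j\le2$.

If there is no bridge and $s_1=0$, all pairs in the neck are again deep, so there are at most two. We have $\pi_j\le1$ unless $\mu_w=\ell_j$. In that case, \eqref{eq:ylog} forces $\mu\le s<\ell_j$, and \eqref{eq:nonres} gives $\pi_j\le0$.

\subsection{The theta graph}
By \eqref{eq:triangle}, at most two central pairs have a given $\alpha$. If $\bar w\in\boldsymbol\mu$, there are at most two central pairs altogether. Indeed, the $|\bar u_j|$ are then fixed, and the critical disc lies at a real point, which is its own conjugate.

\subsubsection*{The case $s_1=0$}
All pairs in necks are deep. If $\Lambda=\Lambda_w$, then $\bar w\in\boldsymbol\mu$ and we have at most $2+6$ pairs. So assume that $\Lambda\ne\Lambda_w$. Each occupied neck contains one pair and has length greater than $2s_2$.

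If $\mu_w<\mu$, then $\alpha=0$ for all central points outside the critical disc. The total is at most $2+2+3$. So assume that $\mu_w\ge\mu$. Then \eqref{eq:ylog} gives $\mu\le s_2$.

Suppose first that all the $k_j$ are nonzero. If $\ord F\le2\mu$, then $\pi_j\le2$ for all necks, and $\pi_j\le0$ for occupied necks. Lemma~\ref{lem:count} gives a total of at most $3+2+2+1$.

If $\ord F>2\mu$, then $\mu_w=\mu$ by \eqref{eq:nonres}. By \eqref{eq:crit}, we have $\ord A>\mu$, so $\overline{Dh}$ has no pole at the critical disc. By Lemma~\ref{lem:count}(3), every neck of length $\mu$ has $n_0=3$. Outside the critical disc, $\alpha$ is a fixed multiple of $\overline{Dh}(\bar u)$.

If no neck has length $\mu$, this function is constant by \eqref{eq:Dh}, and the total is at most $2+2+3$. Otherwise exactly one neck has length $\mu$, say neck $3$. It is unoccupied, and $k_1=k_2$. Then $\overline{Dh}$ is a polynomial of degree one in $x=(\bar u_1-\bar u_2)/(\bar u_1+\bar u_2)$. Since $\alpha$ is real, $x$ lies on a real line. Since $|\bar U|$ is fixed, so is $|1-x^2|$. This leaves at most four values of $x$, and the total is at most $4+2+2$.

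Suppose next that $k_3=0$. Then $\omega$ has no central zero, neck $3$ is unoccupied, and its function $y$ satisfies $Dy=0$. We use $y$ as the coordinate on the half-neck $0<\ord y<\ell_3/2$. By \eqref{eq:y}, the coefficient of $y^{-n}$ in $h$ has order at least $n\ell_3/2$, with equality for $n=2$ and $n=4$. Thus $\pi_3\le2\ord F/\ell_3$, and there are at most $\sum\pi_j$ central pairs.

If $\ord F\le2\mu$, the total is at most $4+2+1$. Otherwise $\mu_w=\mu$, and no neck has length $\mu$, since $n_0=2$ on the other two necks. As $D(u_1/u_2)=0$, we have $\sigma_1=\sigma_2$. Then $\overline{Dh}$ is constant by \eqref{eq:Dh}, so $\alpha$ is constant on the center. The total is at most $2+2$.

\subsubsection*{The case $s_1>0$}
Now $\bar w,\bar\rho,\bar q_j$ and $\bar v_1$ are roots of unity. The center contains at most two pairs, and each neck contains at most three. Call a neck \emph{rich} if it contains three. We may assume that some neck is rich, so that $\Lambda$ is a line. We may also assume that all necks are occupied, so that $\ell_*\ge2s_1$.

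A central point has the form $u_j=\bar u_je^{X_j}$, with $\bar u=(1,\zeta_3^{\pm1},\zeta_3^{\mp1})$ and
\[
X_{j+1}-X_{j+2}=\alpha k_j\log w+p_0m_j\log\rho.
\]
Equation \eqref{eq:Theta} gives
\begin{equation}\label{eq:vertex}
\sum_j(X_j+q_j)\bar u_j=o(X)+o(t^{\ell_*}).
\end{equation}
The coefficients of $t^{s_1}$ in the three differences have rational ratios. If they were not all zero, $\sum X_j\bar u_j$ would have order $s_1<\ell_*$, contradicting \eqref{eq:vertex}. So $(\alpha k_j,p_0m_j)\in\Lambda$ for all $j$.

Suppose that $\Lambda=\Lambda_w$. A rich neck has one pair that is not deep, so $m_j\ne0$ and the center is empty. Its two deep pairs lie at the midpoint, so $n_0=3$. Hence only one neck is rich, and the total is at most seven.

Suppose that $\Lambda\ne\Lambda_w$. Let $\eps\in\log\rho+\QQ\log w$ correspond to $\Lambda$, so that $\ord\eps=s_2$. At a central point we may take $X_j=p_0\sigma_j\eps$. A rich neck $j$ contains a deep point $P''$, with $s_2<\ell_j/2$ and $y(P'')=p(s_2)m_j\eps$. Since $|\overline{y(P'')}|=1$ and $0<p(s_2)<p_0$, we obtain
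\begin{equation}\label{eq:rich}
|p_0m_j\bar\eps|>1.
\end{equation}
It also contains two points $P,P'$ of depth $s_1$. Their leading coefficients have rational ratio, so $\xi(P')=-\xi(P)$. Then $y(P)+y(P')$ has order greater than $s_1$, and \eqref{eq:ylog} gives
\[
y(P)+y(P')=N\,y(P''),\qquad N=2p(s_1)/p(s_2)>2.
\]
By \eqref{eq:v2}, there are two possibilities for this neck:
\begin{equation}\label{eq:two}
s_2=2s_1\ \text{ and }\ |\varkappa|>1,\qquad\text{or}\qquad s_2\ge2s_1+\ell_*\ \text{ and }\ \varkappa=0.
\end{equation}
The neck with the largest $|k_j|$ has $|\varkappa|\le1/2$, and at most one neck has $\varkappa=0$. So at most two necks are rich. The total can exceed eight only in the following two situations.

\emph{Two rich necks and a central point.} The rich necks are longer than $s_2$. So \eqref{eq:vertex} forces the third neck to have length $s_2$, and it gives $|p_0\bar\eps\sum\sigma_j\bar u_j|=1$. But $|\sum\sigma_j\bar u_j|^2=\frac12\sum m_j^2$. By \eqref{eq:rich}, two of the numbers $m_j^2$ would then exceed half of their sum, which is impossible.

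\emph{One rich neck and two central points.} Now \eqref{eq:vertex} holds for both values of $\bar u$. So the three quantities $p_0\sigma_j\eps+q_j$ agree to leading order. This forces $\ell_*=s_2$, and \eqref{eq:rich} shows that both other necks have length $s_2$. By \eqref{eq:two}, we have $s_2=2s_1$. All pairs in these two necks therefore lie at the midpoints. At most one of the two necks has $n_0=3$, so the total is at most $3+2+1+2=8$.

This completes the proof of Proposition~\ref{prop:split}. \qed

\section{Proof of the main theorem}

\subsection{Reductions}
Let $\mathcal M$ be the variety parametrizing an equation
\[
Y^2=X(X-1)(X-e_1)(X-e_2)(X-e_3)
\]
of a curve of genus two, together with points $P_1,\dots,P_9$ from nine distinct pairs. Call a point of $\mathcal M$ \emph{special} if all the $[P_i]$ vanish. By Raynaud's theorem, each isomorphism class of curves gives finitely many special points.

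Suppose that Theorem~\ref{thm:main} fails. Then there are infinitely many special points. Choose an irreducible subvariety $Z\subseteq\mathcal M$ of minimal positive dimension in which they are Zariski dense. The generic curve $C$ over $K=\CC(Z)$ is not isotrivial.

Let $B$ be the smallest abelian subvariety of $J^9_{\bar K}$ containing a positive multiple $Q$ of $(P_i-W)_i$. Then $[P_i]\in\Hom^0(B,J)\,Q$ for every $i$. If $B=0$, minimality makes $Z$ a curve, which contradicts Theorem~\ref{thm:geom}. So $B\ne0$.

We claim that $B$ is simple and that $\dim B=\dim Z$. Spread $B$ out over a smooth open subset of a finite cover of $Z$. By Theorem~\ref{thm:GH}, the Betti map of $Q$ is a submersion on a nonempty analytic open set. Let $B'\subsetneq B$ be an abelian subvariety, and fix a rational value taken there by the Betti coordinates of $Q$ in $B/B'$. This defines an open piece of an algebraic subvariety of dimension $\dim Z-\dim(B/B')$. The remaining Betti coordinates are submersive on it, so special points are dense in it. By minimality, this dimension is zero for every such $B'$. The claim follows.

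\subsection{Conclusion}
If $\dim B=1$, we contradict Proposition~\ref{prop:split}. Hence $Z$ is a surface, and $J$ is simple and isogenous to $B$. By Proposition~\ref{prop:simple}, the image of $Z$ in $\mathcal M_2$ is a curve. Let $K_0\subseteq\bar K$ be the algebraic closure of its function field.

The curve $C$ is defined over $K_0$, but not all the $P_i$ are. Any two non-torsion $P_i$ are related, modulo torsion, by an invertible element of $\End^0(J)$. So each of them is transcendental over $K_0$, and they all pull back $H^0(C,\Omega^1)$ to the same subspace of $\Omega^1_{\bar K/K_0}$.

A function field of genus two is generated by $x=\omega_2/\omega_1$ and $dx/\omega_1$, for any basis $\omega_1,\omega_2$ of regular differentials. Hence the non-torsion $P_i$ all generate the same field over $K_0$, and they differ by automorphisms of $C$. A non-isotrivial curve of genus two with simple Jacobian has no automorphisms other than $1$ and $\iota$. So only one pair is non-torsion. The other eight pairs contradict Theorem~\ref{thm:geom}. \qed

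\section{An application to Pell equations}
Let $f\in\CC[X]$ be a squarefree sextic. Call $x_0\in\CC$ a \emph{Pell point} of $f$ if $f(x_0)\ne0$ and
\[
A^2-fB^2=(X-x_0)^{2n}
\]
has a solution with $n\ge1$, $A,B\in\CC[X]$, $B\ne0$ and $\deg A\le n$. After moving $x_0$ to infinity, this is Abel's polynomial Pell equation.

\begin{cor}
Outside finitely many $\mathrm{GL}_2(\CC)$-orbits, a squarefree sextic has at most eight Pell points. Infinitely many orbits contain a sextic with exactly eight.
\end{cor}

\begin{proof}
Let $P$ be a point above $x_0$ on the curve $C\colon Y^2=f(X)$. Solutions correspond to nonconstant functions $(A+BY)/(X-x_0)^n$ of norm one whose divisor is a multiple of $P-\iota P$. So $x_0$ is a Pell point exactly when $P\in T(C)$. The assertions follow from Theorem~\ref{thm:main} and \cite{Poo}.
\end{proof}

\end{document}
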